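\documentclass[11pt]{amsart}
\usepackage{amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\iso}{\text{\rm iso}}
\newcommand{\tr}{\text{\rm tr}}

\begin{document}

\title[Large-scale flexibility of positive isotropic curvature]{Large-scale flexibility of manifolds with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Gromov proposed that a simply connected manifold with isotropic curvature at least $1$ should look like a tree at large scales. The formulation in terms of Urysohn width was recently disproved by Chow and Wang. We show that the weaker formulations in terms of hyperbolicity and of Gromov-Hausdorff limits fail as well, in every dimension $n \geq 4$.

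In the first part, we construct a local deformation which doubles a geodesic segment. It does not change the underlying manifold, and it preserves any strict positive lower bound for the isotropic curvature.

In the second part, we iterate this deformation. We prove that every locally finite CAT(0) square complex, with its $\ell^1$ metric, can be approximated by complete $(n-3)$-connected $n$-manifolds with arbitrarily large isotropic curvature. Such manifolds can be quasi-isometric to $\mathbb{Z}^2$, to a product of two free groups, to an infinite simple group, or to an infinite group with property (T).

In the third part, we show that every Riemannian two-sphere is a Gromov-Hausdorff limit of metrics on $S^n$ whose isotropic curvature tends to infinity.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the metric consequences of a positive lower bound for the isotropic curvature. This curvature condition goes back to Micallef and Moore \cite{Micallef-Moore}. We assume throughout that $n \geq 4$, and we use the following notation:

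\begin{definition}
Given an algebraic curvature tensor $R$, let $\iso(R)$ denote the minimum of
\[R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\]
over all orthonormal four-frames. For a Riemannian metric $g$, we write $\iso(g)>\sigma$ if $\iso(R)>\sigma$ at each point.
\end{definition}

The function $\iso$ is concave. It equals $4$ on the unit sphere, and it is nonnegative on tensors with nonnegative curvature operator.

The topology of compact manifolds with $\iso(g)>0$ has been studied by Ricci flow with surgery. This was done by Hamilton \cite{Hamilton} and Chen, Tang, and Zhu \cite{Chen-Tang-Zhu} for $n=4$, by Brendle \cite{Brendle} for $n \geq 12$, and by Brendle and Tsiamis \cite{Brendle-Tsiamis} for all $n \geq 5$. If such a manifold contains no non-trivial incompressible $(n-1)$-dimensional space form, then it is a connected sum of standard quotients of $S^n$ and $S^{n-1} \times \mathbb{R}$ (see \cite{Huang} for work on removing the hypothesis). Its universal cover is therefore quasi-isometric to a tree, with constants that depend on the metric.

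It is natural to ask how much of this picture is forced by the inequality $\iso(g)>\sigma$ alone. In analogy with three-manifolds of positive scalar curvature \cite{Gromov-Lawson}, Gromov \cite{Gromov} conjectured that the universal cover has Urysohn $1$-width at most $C(n) \, \sigma^{-\frac{1}{2}}$. Chow and Wang \cite{Chow-Wang} found counterexamples on $S^n$, which are built from the hyperbolic plane. The hyperbolic plane has infinite $1$-width, but it still resembles a tree in a weaker sense. This suggests two questions. Is a complete simply connected manifold with $\iso(g)>\sigma>0$ hyperbolic in the sense of Gromov? Does a sequence of such manifolds with $\sigma \to \infty$ have only trees as Gromov-Hausdorff limits?

Our main result shows that both answers are negative. By the $\ell^1$ metric on a square complex, we mean the path metric obtained from the $\ell^1$ norm on each unit square.

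\begin{theorem}
\label{main.theorem}
Let $X$ be a locally finite CAT(0) cube complex of dimension at most $2$, with its $\ell^1$ metric $d_X$. Let $n \geq 4$, $\sigma>0$, and $\varepsilon>0$. Then there exist an open set $M \subset S^n$, a complete metric $g$ on $M$ with $\iso(g)>\sigma$, and a map $F: X \to M$ with the following properties:
\begin{itemize}
\item[(i)] $M$ is $(n-3)$-connected. If $X$ is finite, then $M=S^n$.
\item[(ii)] For all $x,y \in X$,
\[(1-\varepsilon) \, d_X(x,y)-\varepsilon \leq d_g(F(x),F(y)) \leq (1+\varepsilon) \, d_X(x,y)+\varepsilon.\]
\item[(iii)] Every point of $M$ has distance at most $\varepsilon$ from $F(X)$.
\end{itemize}
\end{theorem}

The condition that $M$ be simply connected is essential to the statement. Without it, one could thicken a fine graph in $X$, using the connected sum construction of Micallef and Wang \cite{Micallef-Wang}.

The same method applies to complexes made of triangles:

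\begin{corollary}
\label{groups}
Let $G$ be a group which acts properly and cocompactly by isometries on a locally finite two-dimensional CAT(0) complex, made either of unit squares or of unit equilateral triangles. Then, for each $n \geq 4$, the group $G$ is quasi-isometric to a complete $(n-3)$-connected $n$-manifold with $\iso(g)>1$.
\end{corollary}

Examples include $\mathbb{Z}^2$, the product $F_2 \times F_2$ of two free groups, the simple groups of Burger and Mozes \cite{Burger-Mozes}, and cocompact lattices in $SL_3(\mathbb{Q}_p)$, which have property (T).

For surfaces, no assumption on the curvature of the limit is needed:

\begin{theorem}
\label{surfaces}
Let $(\Sigma,h_0)$ be a compact connected Riemannian surface with non-empty boundary. Let $n \geq 4$, $\sigma>0$, and $\varepsilon>0$. Then $\partial(\Sigma \times B^{n-1})$ admits a metric $g$ with $\iso(g)>\sigma$ whose Gromov-Hausdorff distance from $(\Sigma,h_0)$ is less than $\varepsilon$. In particular, every Riemannian two-disk and every Riemannian two-sphere is a limit of metrics $g_j$ on $S^n$ with $\iso(g_j)>j$.
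\end{theorem}

We briefly describe the proofs and their relation to earlier work. Chow and Wang \cite{Chow-Wang} observed that a superharmonic warping function over a surface can produce positive isotropic curvature. In Section \ref{warped.products}, we give a variant of their criterion.

The main new ingredient is the construction in Section \ref{wall}. We surround a geodesic segment by a wall of prescribed thickness, which is open at both ends and occupies an arbitrarily thin tube in the original metric. The axis keeps almost its original length, and so does a parallel curve outside the wall. Thus, there are now two almost minimizing curves, far apart from each other, where there was one. This may be compared with the drawstrings of \cite{Lee-Naber-Neumayer} and \cite{Kazaras-Xu}, which shorten a curve while almost preserving a lower bound for the scalar curvature. In Section \ref{doubling}, we insert the wall into an arbitrary metric. In Section \ref{proof.of.main.theorem}, we build a square complex one vertex at a time, and we keep track of the topology by a general position argument.

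Theorem \ref{surfaces} is proved in Section \ref{proof.for.surfaces}. There, we prescribe distances by changing a metric near a finite network of curves; the same idea appears in \cite{Lee-Topping} in the setting of scalar curvature.

Our results are constructions, and they fall short of a complete description of the possible limits. In particular, we do not know whether a three-dimensional limit can occur, or whether $\iso(g)>1$ implies a bound for the Urysohn $2$-width in all dimensions.

\section{Warped products over a surface}

\label{warped.products}

Let $(B,h)$ be a Riemannian surface with Gauss curvature $K$, and let $f$ be a positive function on $B$. We consider the metric $g = h+f^2 \, g_{S^{n-2}}$, and we put
\[\kappa = \frac{1-|df|^2}{f^2}, \qquad A = -\frac{\nabla^2 f}{f}.\]
Let $v = g-h$ denote the vertical part of the metric. The curvature tensor of $g$ is
\[R = \frac{1}{2} \, \kappa \, v \owedge v + A \owedge v + \frac{1}{2} \, K \, h \owedge h,\]
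where $(S \owedge T)_{ijkl} = S_{ik} T_{jl} - S_{il} T_{jk} - S_{jk} T_{il} + S_{jl} T_{ik}$. Note that the isotropic curvature of $S \owedge g$ on an orthonormal four-frame is $2(S_{11}+S_{22}+S_{33}+S_{44})$.

\begin{lemma}[cf. Chow-Wang \cite{Chow-Wang}, Lemma 3.1]
\label{criterion}
Suppose that
\[\kappa \geq c, \qquad \tr(A) \geq 2c, \qquad A+\kappa \, h \geq 2c \, h, \qquad K+\kappa \geq 2c.\]
Then $\iso(R) \geq 4c$.
\end{lemma}

\textbf{Proof.}
Subtracting $\frac{c}{2} \, g \owedge g$ from $R$ replaces $(\kappa,A,K)$ by $(\kappa-c,A-ch,K-c)$. Hence, we may assume that $c=0$.

We write $A=A_0+A_1$, where $A_1 \geq 0$, $\tr(A_0)=0$, and $A_0 \leq \kappa h$. If $A \geq 0$, we take $A_0=0$. Otherwise, $A = \text{\rm diag}(-\mu,\lambda)$ with $0<\mu \leq \min\{\kappa,\lambda\}$, and we take $A_0 = \text{\rm diag}(-\mu,\mu)$. Since $B$ is two-dimensional, $A_0 \owedge h = 0$. This gives
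\[R = \Big ( \frac{1}{2} \, \kappa g - (\kappa h-A_0) \Big ) \owedge g + \frac{1}{2} \, (K+\kappa) \, h \owedge h + A_1 \owedge v.\]
The last two terms have nonnegative curvature operator. The form $\kappa h-A_0$ is nonnegative and has trace $2\kappa$, so its trace over any four-plane is at most $2\kappa$. Therefore, the first term has nonnegative isotropic curvature. \\

We will use $f$ as a coordinate, so that $h = a^2 \, df^2+b^2 \, dt^2$ for positive functions $a,b$ of $(f,t)$. Let $D = f \, \frac{\partial}{\partial f}$. With respect to the orthonormal frame $\{a^{-1} \partial_f,b^{-1} \partial_t\}$, we have
\begin{equation}
\label{formula.A}
\kappa = \frac{1-a^{-2}}{f^2}, \quad A_{11} = \frac{D \log a}{a^2f^2}, \quad A_{22} = -\frac{D \log b}{a^2f^2}, \quad A_{12} = \frac{\partial_t \log a}{abf},
\end{equation}
and
\begin{equation}
\label{formula.K}
\begin{aligned}
K = &-\frac{1}{a^2f^2} \, \Big ( D^2 \log b - D \log b + D \log b \cdot D \log \frac{b}{a} \Big ) \\
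&- \frac{1}{b^2} \, \Big ( \partial_t^2 \log a + \partial_t \log a \cdot \partial_t \log \frac{a}{b} \Big ).
\end{aligned}
\end{equation}

\section{A wall around a geodesic in the round sphere}

\label{wall}

Near a geodesic, the metric of constant curvature $1$ takes the form
\[\bar{g} = p^{-2} \, df^2+p^2 \, dt^2+f^2 \, g_{S^{n-2}}, \qquad p = \sqrt{1-f^2}.\]
Here, $t \in \mathbb{R}$, and $f$ is the sine of the distance from the geodesic.

The idea is to multiply the base metric by a conformal factor which is very large in a thin shell around the axis. This does not affect the superharmonicity of $f$. It decreases $|df|$, and the resulting increase in $\kappa$ outweighs the negative curvature of the base. Two corrections are needed. One restores the uniform bound $-\Delta f \geq 2f$, and the other makes the metric smooth along the axis. Both lengthen the axis, and the point is that they do so by an arbitrarily small amount.

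Throughout this section, we fix numbers $W>0$ and $0<\eta \leq \frac{1}{100}$. Given $\rho>0$, we introduce a variable $\tau \in [0,\infty)$ by $f=\rho e^{-\tau}$, so that $D=-\partial_\tau$. We first construct the profile of the wall:

\begin{lemma}
\label{profile}
If $\rho$ is sufficiently small, there exist smooth functions $0 \leq \varphi_0 \leq \beta_0$ of $\tau \in [0,\infty)$ and a number $\tau_1>0$ with the following properties:
\begin{itemize}
\item[(i)] $\varphi_0=\beta_0$ on $[0,\tau_1]$, and both functions vanish near $\tau=0$.
\item[(ii)] On $[\tau_1,\infty)$, we have $\beta_0=\eta$ and $-\eta \leq \varphi_0' \leq 0$. Moreover, $\varphi_0=0$ on $[\tau_1+2,\infty)$.
\item[(iii)] $|\beta_0'|+|\beta_0''| \leq \min \{2,\frac{1}{10} \, \varphi_0\}+\eta f^2$.
\item[(iv)] $\varphi_0 \leq 1+\tau$ and $f e^{\varphi_0} \leq 2\rho$. Moreover,
\[W-2\rho \leq \int_0^\infty f e^{\varphi_0} \, d\tau \leq W+202\rho, \qquad \int_0^\infty f^2 e^{2\varphi_0} \varphi_0 \, d\tau \leq (W+1)^2.\]
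\end{itemize}
\end{lemma}

\textbf{Proof.}
We consider $y = 20 \log(1+e^w)$, where $w$ is a smooth function with $|w'| \leq \frac{1}{20}$ and $|w''| \leq \frac{1}{400}$. Let $s = \frac{e^w}{1+e^w}$. Then $s \leq \min\{1,\frac{y}{20}\}$, $|y'| \leq s$, and $|y''| \leq \frac{s}{10}$. Hence,
\[|y'|+|y''| \leq \min \Big \{ 2,\frac{y}{10} \Big \},\]
and the function $m = f e^y$ is nonincreasing.

We start with $w = w_0+\frac{\tau}{20}$. Fix a cutoff function $\chi$ with values in $[0,1]$ which vanishes near $0$ and equals $1$ on $[1,\infty)$. We choose $w_0$ so negative that $y \leq \frac{1}{2}$ and $|(\chi y)'|+|(\chi y)''| \leq \eta f^2$ on $[0,1]$. In particular, $m \leq 2\rho$ and $y \leq 1+\tau$.

For this choice of $w$, we have $m \geq \rho e^{20w_0}$. Hence, there is a number $\tau_0$ such that $\int_0^{\tau_0} m \, d\tau = W$. Since $W \leq \rho \, e^{y(\tau_0)}$, we have $\tau_0>1$ and $y(\tau_0)>\eta$ if $\rho$ is small. We now modify $w$ beyond $\tau_0$, keeping the bounds on $w'$ and $w''$. On $[\tau_0,\tau_0+100]$, we decrease $w'$ to $0$. After that, we let $w$ decrease slowly, in such a way that $y=\eta$ on some interval $[\tau_1,\infty)$. Since $y$ is nonincreasing on $[\tau_0+100,\infty)$, we obtain
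\[\int_{\tau_0}^\infty m \, d\tau \leq 101 \, m(\tau_0) \leq 202\rho.\]

Let $\beta_0 = \chi y$, and choose $\varphi_0$ so that (i) and (ii) hold. Then (iii) holds, and so do the first three statements in (iv). Finally, $m$ is nonincreasing, so $\tau \, m(\tau) \leq W+202\rho$. This gives $my \leq W+204\rho$, hence $\int_0^\infty m^2 y \, d\tau \leq (W+1)^2$ if $\rho$ is small. \\

Let $\zeta: \mathbb{R} \to [0,1]$ be a smooth function with compact support. For $f \leq \rho$, we put
\[\varphi = \zeta(t)^4 \, \varphi_0, \qquad \beta = \zeta(t)^4 \, \beta_0, \qquad a = \frac{e^\varphi}{p}, \qquad b = \frac{\Phi \, e^\beta}{p},\]
where
\[\Phi(f,t) = (1-\rho^2) \, \exp \bigg ( 2 \int_f^\rho s \, a(s,t)^2 \, ds \bigg ).\]
We define
\[g_{\text{\rm wall}} = a^2 \, df^2+b^2 \, dt^2+f^2 \, g_{S^{n-2}}.\]
If $\zeta(t)=0$, or if $f$ is close to $\rho$, then $\Phi=p^2$ and $g_{\text{\rm wall}}=\bar{g}$. For $f$ close to $0$, we have $a=p^{-1}$ and $b = b(0,t) \, p$. Thus, $g_{\text{\rm wall}}$ is smooth across the axis, and has constant curvature $1$ near it.

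Since $a \geq p^{-1}$, we have $\Phi \geq p^2$ and $b \geq p \, e^\varphi$. In particular, $g_{\text{\rm wall}} \geq \bar{g}$.

\begin{proposition}
\label{wall.metric}
If $\rho$ is sufficiently small (depending on $W$, $\eta$, and $\zeta$), then the following statements hold:
\begin{itemize}
\item[(i)] $\iso(g_{\text{\rm wall}}) \geq 2$.
\item[(ii)] $b(0,t) \leq e^{2\eta}$ for all $t$.
\item[(iii)] $\int_0^\rho a(f,t) \, df \leq W+\eta$ for all $t$. If $\zeta(t)=1$, then $\int_0^\rho a(f,t) \, df \geq W-\eta$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Statement (iii) follows from Lemma \ref{profile} (iv). The same lemma gives $fa \leq 3\rho$, hence $\log \Phi(0,t) \leq 6\rho \, (W+\eta)$. This implies (ii).

To prove (i), we put
\[N = \frac{1-e^{-2\varphi}}{f^2} \geq 0.\]
We denote by $E$ any quantity which is bounded in absolute value by $\epsilon(\rho) \, (N+1)$, where $\epsilon(\rho) \to 0$ as $\rho \to 0$. For example, $e^{-2\varphi} = 1-f^2N = 1+E$.

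\textit{Step 1:} We estimate the radial derivatives. Note that $2\varphi e^{-2\varphi} \leq f^2N$ and $\min\{2,\varphi\} \leq 3f^2N$. Using Lemma \ref{profile} (iii) and the inequality $a^{-2} \leq e^{-2\varphi}$, we obtain
\begin{equation}
\label{radial.1}
\frac{|D\beta|+|D^2\beta|}{a^2f^2} \leq \frac{N}{20}+\eta, \qquad D\beta = E.
\end{equation}
Parts (i) and (ii) of Lemma \ref{profile} give
\begin{equation}
\label{radial.2}
0 \leq D(\varphi-\beta) \leq \eta, \qquad D\beta \cdot D(\varphi-\beta) = 0.
\end{equation}

\textit{Step 2:} We estimate the derivatives with respect to $t$. For each $\theta>0$, Young's inequality gives
\[\frac{|\partial_t \varphi|}{f}+|\partial_t^2 \varphi| \leq C \, \Big ( \frac{\zeta^3}{f}+\zeta^2 \Big ) \, \varphi_0 \leq \theta \, \frac{\varphi}{f^2}+C(\theta) \, f^2 \varphi_0.\]
Moreover, $f^2\varphi_0 \leq \rho^2 e^{-2\tau}(1+\tau) \leq \rho^2$. Since $\theta$ is arbitrary, it follows that
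\begin{equation}
\label{axial}
e^{-2\varphi} \, \Big ( \frac{|\partial_t \varphi|}{f}+|\partial_t^2 \varphi| \Big ) = E.
\end{equation}
In addition,
\begin{equation}
\label{flux}
|\partial_t \log \Phi| \leq C \int_0^\infty f^2 e^{2\varphi_0} \varphi_0 \, d\tau \leq C \, (W+1)^2,
\end{equation}
where $C$ does not depend on $\rho$.

\textit{Step 3:} We estimate $\kappa$ and $A$. By definition,
\[D \log a = D\varphi+\frac{f^2}{p^2}, \qquad D \log b = D\beta+u, \qquad u := \frac{f^2}{p^2}-2f^2a^2.\]
Substituting this into (\ref{formula.A}) gives $\kappa = N+e^{-2\varphi} = N+1+E$ and
\[A_{11} = \frac{D\varphi}{a^2f^2}+e^{-2\varphi}, \qquad A_{22} = -\frac{D\beta}{a^2f^2}+2-e^{-2\varphi}.\]
Since $ab \geq e^{2\varphi}$, the estimate (\ref{axial}) implies $A_{12}=E$. Using (\ref{radial.1}) and (\ref{radial.2}), we conclude that
\[\tr(A) \geq 2, \qquad A \geq \Big ( 1-\frac{N}{20}-\eta+E \Big ) \, h.\]

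\textit{Step 4:} We estimate $K$. We have $D \log \frac{b}{a} = -D(\varphi-\beta)-2f^2a^2$. Hence, the first line in (\ref{formula.K}) is the sum of three terms:
\begin{align*}
J_1 &= -\frac{D^2\beta-D\beta}{a^2f^2}, \\
J_2 &= -\frac{Du-u}{a^2f^2} = 2+4 \, D\varphi+\frac{4f^2}{p^2}-e^{-2\varphi} \, \Big ( \frac{2}{p^2}-1 \Big ), \\
J_3 &= \frac{(D\beta+u)(D(\varphi-\beta)+2f^2a^2)}{a^2f^2} = 2 \, D\beta+2u+\frac{u}{a^2f^2} \, D(\varphi-\beta).
\end{align*}
Note that $|u| \leq 2f^2a^2 \leq 18\rho^2$. By (\ref{radial.1}) and (\ref{radial.2}),
\[J_1 \geq -\frac{N}{20}-\eta, \qquad J_2 \geq 1+E, \qquad J_3 \geq -2\eta+E.\]
The second line in (\ref{formula.K}) equals
\[-\frac{1}{b^2} \, \big ( \partial_t^2 \varphi+\partial_t \varphi \cdot \partial_t(\varphi-\beta)-\partial_t \varphi \cdot \partial_t \log \Phi \big ).\]
Since $0 \leq \varphi_0 \leq \beta_0$, the middle term in the bracket is nonpositive. The other two terms contribute $E$, in view of (\ref{axial}), (\ref{flux}), and the inequality $b \geq p \, e^\varphi$. Thus,
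\[K \geq 1-\frac{N}{20}-3\eta+E.\]

Consequently, if $\rho$ is sufficiently small, the hypotheses of Lemma \ref{criterion} hold with $c=\frac{1}{2}$. This proves (i). \\

The same profile gives a long thin finger at a point. Constructions of this kind are well known (cf. \cite{Micallef-Wang}). Near a point, the round metric takes the form $p^{-2} \, df^2+f^2 \, g_{S^{n-1}}$.

\begin{corollary}
\label{finger}
If $\rho$ is sufficiently small, then the metric
\[g_{\text{\rm finger}} = p^{-2} e^{2\varphi_0} \, df^2+f^2 \, g_{S^{n-1}}\]
satisfies $\iso(g_{\text{\rm finger}}) \geq 2$. Its radial segments from $f=0$ to $f=\rho$ have length in $[W-\eta,W+\eta]$.
\end{corollary}

\textbf{Proof.}
Let $\kappa$ and $A_{11}$ be as above, with $\zeta=1$, and let $\nu$ be the unit radial covector. The curvature tensor is $\big ( \frac{1}{2} \, \kappa \, g_{\text{\rm finger}}+(A_{11}-\kappa) \, \nu \otimes \nu \big ) \owedge g_{\text{\rm finger}}$. Hence, the isotropic curvature is at least $\min\{4\kappa,2\kappa+2A_{11}\}$, and this is at least $2$ by Step 3. The second statement follows from Lemma \ref{profile} (iv).

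\section{Doubling a geodesic}

\label{doubling}

We now insert these models into an arbitrary metric. We say that a subset of an $n$-manifold is \textit{thin} if it is a finite union of images of smooth maps from closed balls of dimension at most $n-2$.

\begin{proposition}
\label{doubling.a.geodesic}
Let $(S,g)$ be a compact connected $n$-manifold with $\iso(g)>\sigma>0$ and distance function $d$. Let $Z \subset S$ be thin, and let $x,y \in S$ satisfy $d(x,y) \leq 3$. Put $\ell = \frac{1}{2} \, d(x,y)$ if $x \neq y$, and $\ell=1$ if $x=y$. Given $\varepsilon \in (0,1)$, there exist an open set $U \subset B_g(x,4) \setminus Z$, a point $z \in U$, and a metric $g'$ with $\iso(g')>\sigma$ and distance function $d'$, such that:
\begin{itemize}
\item[(i)] $g'=g$ outside a compact subset of $U$, and $g' \geq (1-\varepsilon)^2 \, g$.
\item[(ii)] $d'(q,q') \leq d(q,q')+\varepsilon$ for all $q,q' \notin U$.
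\item[(iii)] $d'(q,z) \leq 6$ for all $q \in U$.
\item[(iv)] $\big | d'(z,q)-\ell-\min\{d(x,q),d(y,q)\} \big | \leq \varepsilon$ for all $q \notin U$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Let $\delta>0$ be small. In the following, $C$ denotes a constant which depends only on the diameter of $(S,g)$. It suffices to prove the assertion with $C\delta$ in place of $\varepsilon$. There are two cases.

\textit{Case 1:} Suppose that $x \neq y$. We claim that there is a minimizing unit-speed geodesic $\gamma: [0,L] \to S \setminus Z$ with $d(\gamma(0),x)<\delta$ and $d(\gamma(L),y)<\delta$.

To see this, we shorten a minimizing geodesic from $x$ to $y$ slightly. By continuity of the distance to the cut locus, all nearby geodesics of the same length are minimizing. The unit vectors whose geodesics meet $Z$ lie in finitely many smooth images of manifolds of dimension at most $(n-2)+(n-1)+1$. The unit tangent bundle has dimension $2n-1$, so these vectors form a null set. This proves the claim.

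Let $t$ denote the axial Fermi coordinate along $\gamma$, and let $r$ denote the radial one. We put $U = \{0<t<L, \, r<r_0\}$, where $r_0<\delta$. We choose $r_0$ so small that the coordinates are defined near $\bar{U}$, the set $\bar{U}$ is disjoint from $Z$, and lengths in $\bar{U}$ agree with Euclidean coordinate lengths up to a factor of $1 \pm \delta$.

By Lemma \ref{interpolation}, we can change $g$ on a compact subset of $U$ so that it becomes the standard metric of constant curvature $\sigma$ near $\gamma([\delta,L-\delta])$. This preserves the inequality $\iso>\sigma$, changes lengths by a factor of at most $1 \pm \delta$, and does not change the metric on $\gamma$.

In the region of constant curvature, we insert the metric $\sigma^{-1} \, g_{\text{\rm wall}}$, with $W=4\sqrt{\sigma}$ and with $\eta$ and $\rho$ sufficiently small. After rescaling the axial variable, we may take $\zeta$ to be supported in $(\delta,L-\delta)$ and equal to $1$ on $[2\delta,L-2\delta]$. Let $g'$ denote the resulting metric, and let $z=\gamma(\frac{L}{2})$.

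By Proposition \ref{wall.metric}, we have $\iso(g')>\sigma$, and (i) holds. Moreover, $\gamma$ has speed at most $1+\delta$ with respect to $g'$. The radial segments across the wall have length at most $4+\delta$, and they have length at least $4-\delta$ where $\zeta=1$.

To verify (ii), we consider a minimizing geodesic in $(S,g)$ from $q$ to $q'$. If it meets $U$, let $q_1,q_2 \in \partial U$ be its first and last points in $\bar{U}$. Since $\gamma$ is minimizing, $|t(q_1)-t(q_2)| \leq d(q_1,q_2)+2\delta$. Hence, $q_1$ and $q_2$ can be joined by a path in $\partial U$ of length at most $d(q_1,q_2)+C\delta$. Since $g'=g$ outside $U$, (ii) follows.

To verify (iii), we move radially from $q$ to the axis, and then along the axis to $z$. This path has length at most $4+\frac{L}{2}+C\delta \leq 6$.

It remains to verify (iv). The upper bound for $d'(z,q)$ is obtained by following $\gamma$ from $z$ to either endpoint, and then applying (ii). For the lower bound, we consider any path from $z$ to $q$. Let $q_0$ be its first point on the boundary of the region
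\[V = \{2\delta \leq t \leq L-2\delta, \, f \leq \rho\}.\]
By (i), the part of the path after $q_0$ has $g'$-length at least $d(q_0,q)-C\delta$.

If $q_0$ lies on one of the two ends of $V$, then the part before $q_0$ has length at least $\ell-C\delta$, and $q_0$ is within distance $C\delta$ of $x$ or $y$. This gives the desired bound.

Otherwise, $f(q_0)=\rho$. The coefficient $a$ does not depend on $t$ in $V$, so the part before $q_0$ has length at least $4-\delta$. Moreover, $q_0$ is within distance $\ell+C\delta$ of $x$ or $y$. Since $4-\ell \geq \ell$, the bound follows again.

\textit{Case 2:} Suppose that $x=y$. We choose $z \notin Z$ with $d(x,z)<\delta$. Let $U$ be a small geodesic ball around $z$, of radius less than $\delta$, whose closure is disjoint from $Z$. By Lemma \ref{interpolation}, we can make the curvature constant and equal to $\sigma$ near $z$. We then insert $\sigma^{-1} \, g_{\text{\rm finger}}$, with $W=\sqrt{\sigma}$.

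By Corollary \ref{finger}, the new metric satisfies $\iso(g')>\sigma$. Every path from $z$ to $\partial U$ has length at least $1-C\delta$, and the radial ones have length at most $1+C\delta$. Any two points of $\partial U$ can be joined in $\partial U$ by a path of length at most $C\delta$. This implies (i) -- (iv).

\section{Proof of Theorem \ref{main.theorem} and Corollary \ref{groups}}

\label{proof.of.main.theorem}

Proposition \ref{doubling.a.geodesic} is the geometric counterpart of a simple operation on graphs.

\begin{definition}
A locally finite graph $\Gamma$ is called \textit{constructible} if its vertices can be enumerated as $v_0,v_1,\hdots$ so that the following holds. Let $\Gamma_j$ be the subgraph spanned by $v_0,\hdots,v_j$. For each $j \geq 1$, either $v_j$ has exactly one neighbor in $\Gamma_{j-1}$, or it has exactly two, and these have distance $2$ in $\Gamma_{j-1}$.
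\end{definition}

Adding $v_j$ creates no shortcut. Hence, each $\Gamma_j$ is isometrically embedded in $\Gamma$. If $v_k$ and $v_l$ are the earlier neighbors of $v_j$ (possibly with $k=l$), then
\begin{equation}
\label{recursion}
d_\Gamma(v_j,v_i) = 1+\min\{d_\Gamma(v_k,v_i),d_\Gamma(v_l,v_i)\}
\end{equation}
for all $i<j$.

\begin{theorem}
\label{graphs}
Let $\Gamma$ be a constructible graph, let $\sigma>0$, and let $1<\lambda \leq \frac{3}{2}$. Then there exist an $(n-3)$-connected open set $M \subset S^n$, a complete metric $g$ on $M$ with $\iso(g)>\sigma$, and points $x_i \in M$ such that
\[\lambda^{-1} \, d_\Gamma(v_i,v_j) \leq d_g(x_i,x_j) \leq \lambda \, d_\Gamma(v_i,v_j)\]
for all $i,j$. Every point of $M$ has distance at most $7$ from one of the points $x_i$. If $\Gamma$ is finite, then $M=S^n$.
\end{theorem}

\textbf{Proof.}
We fix numbers $1=\lambda_0<\lambda_1<\hdots<\lambda$. We also fix a sequence of smooth maps $\Delta_1,\Delta_2,\hdots$ from closed balls of dimension at most $n-2$ into $S^n$. We choose it so that, for each $m \leq n-2$, it contains a $C^0$-dense set of maps $B^m \to S^n$.

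\textit{Step 1:} We construct metrics $g_j$ on $S^n$ with $\iso(g_j)>\sigma$, and points $x_j \in S^n$. The distance function $d_j$ of $g_j$ will satisfy:
\begin{itemize}
\item[(a)] $\lambda_j^{-1} \, d_\Gamma(v_i,v_{i'}) \leq d_j(x_i,x_{i'}) \leq \lambda_j \, d_\Gamma(v_i,v_{i'})$ for all $i,i' \leq j$.
\item[(b)] Every point has distance at most $7-2^{-j}$ from $\{x_0,\hdots,x_j\}$.
\end{itemize}
Let $g_0$ be a round metric of sufficiently small radius, and let $x_0$ be any point.

Suppose that $g_{j-1}$ and $x_0,\hdots,x_{j-1}$ have been chosen, and let $v_k,v_l$ be the earlier neighbors of $v_j$. By (a), $d_{j-1}(x_k,x_l) \leq 3$. We apply Proposition \ref{doubling.a.geodesic} to $g_{j-1}$, with $x=x_k$, $y=x_l$, and a small number $\varepsilon_j \leq 2^{-j}$. For $Z$, we take the union of $\{x_0,\hdots,x_{j-1}\}$ and the images of $\Delta_1,\hdots,\Delta_j$. We denote the resulting metric, point, and open set by $g_j$, $x_j$, and $U_j$.

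The number $\ell$ lies in $[\lambda_{j-1}^{-1},\lambda_{j-1}]$. Hence, if $\varepsilon_j$ is sufficiently small, (a) follows from (\ref{recursion}) together with statements (i), (ii), and (iv) in Proposition \ref{doubling.a.geodesic}. Property (b) follows from statement (iii) for points in $U_j$, and from statement (ii) for all other points.

If $\Gamma$ is finite, the process stops and the proof is complete. From now on, we assume that $\Gamma$ is infinite.

\textit{Step 2:} We pass to the limit. Since $\Gamma$ is locally finite, $d_\Gamma(v_0,v_j) \to \infty$. The set $U_j$ lies within distance $4$ of $x_k$, so
\[d_{j-1}(x_0,U_j) \geq \lambda^{-1} \, (d_\Gamma(v_0,v_j)-1)-4 \to \infty.\]
Consequently, for each $r>0$, the ball $B_{g_j}(x_0,r)$ and the restriction of $g_j$ to this ball do not depend on $j$ once $j$ is sufficiently large. Let $M \subset S^n$ be the union of these limiting balls, and let $g$ be the limiting metric.

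The set $M$ is open and connected, and $\iso(g)>\sigma$. The closed balls around $x_0$ are compact, so $g$ is complete. For any two points $q,q' \in M$, we have $d_g(q,q') = d_j(q,q')$ if $j$ is sufficiently large. The assertions about distances now follow from (a) and (b).

\textit{Step 3:} We show that $M$ is $(n-3)$-connected. Let $q$ be a point in the image of $\Delta_i$. For $j \geq i$, neither $q$ nor $x_0$ lies in $U_j$. Hence, $d_j(x_0,q) \leq d_{i-1}(x_0,q)+1$ for all $j \geq i$. This shows that the image of each map $\Delta_i$ is contained in $M$.

Now consider a continuous map $\alpha: S^{m-1} \to M$, where $m \leq n-2$. It extends to a continuous map $B^m \to S^n$, which can be uniformly approximated by the maps $\Delta_i$. Since $M$ is open, $\alpha$ is homotopic in $M$ to the boundary values of some $\Delta_i$. Therefore, $\alpha$ is null-homotopic in $M$. This completes the proof of Theorem \ref{graphs}. \\

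It remains to find constructible graphs in two-dimensional complexes. We fix a vertex $v_0$, and we define the level of a vertex to be its distance from $v_0$ in the $1$-skeleton. We enumerate the vertices in order of nondecreasing level.

\begin{lemma}
\label{squares}
The $1$-skeleton of a locally finite CAT(0) cube complex of dimension at most $2$ is constructible.
\end{lemma}

\textbf{Proof.}
The $1$-skeleton is a median graph, and each of its $4$-cycles bounds a square (cf. \cite{Chepoi}). In particular, it is bipartite, so no edge joins two vertices of the same level.

Suppose that $v'$ and $v''$ are distinct lower neighbors of $v$. The median of $v_0,v',v''$ is a common lower neighbor of $v'$ and $v''$. Thus, $v'$ and $v''$ have distance $2$ among the earlier vertices, and the edges $vv'$ and $vv''$ span a square. If $v$ had three lower neighbors, then its link would contain a cycle of length $3$. The link is a flag complex of dimension at most $1$, so this is impossible. \\

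We now prove Theorem \ref{main.theorem}. Let $m$ be a large integer, and subdivide $X$ into cubes of side length $\frac{1}{m}$. By Lemma \ref{squares}, the $1$-skeleton $\Gamma$ of the subdivision is constructible. On its vertex set, we have $d_X = \frac{1}{m} \, d_\Gamma$. We apply Theorem \ref{graphs} with $\lambda \leq 1+\varepsilon$, and we multiply the resulting metric by $m^{-2}$. This only increases the isotropic curvature. For $x \in X$, we define $F(x)=x_i$, where $v_i$ is a vertex closest to $x$. If $m$ is sufficiently large, then $F$ has the required properties.

Corollary \ref{groups} follows from the Milnor-\v{S}varc lemma, Theorem \ref{graphs}, Lemma \ref{squares}, and the following observation:

\begin{lemma}
\label{triangles}
A locally finite two-dimensional CAT(0) complex made of unit equilateral triangles is quasi-isometric to a constructible graph.
\end{lemma}

\textbf{Proof.}
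Such a complex is systolic. We use the projection lemma in Section 7 of \cite{Januszkiewicz-Swiatkowski}: if all vertices of a simplex have level $k \geq 1$, then their common neighbors of level $k-1$ span a non-empty simplex.

Let $\Gamma$ be obtained from the $1$-skeleton by deleting all edges whose endpoints have the same level. The endpoints of a deleted edge have a common lower neighbor. Hence, $\Gamma$ is quasi-isometric to the $1$-skeleton. A vertex and its lower neighbors span a simplex, so there are at most two lower neighbors. If there are two, they are the endpoints of a deleted edge, and therefore have distance $2$ among the earlier vertices of $\Gamma$.

\section{Proof of Theorem \ref{surfaces}}

\label{proof.for.surfaces}

It suffices to achieve a Gromov-Hausdorff distance of at most a fixed multiple of $\varepsilon$. We extend $(\Sigma,h_0)$ to a compact connected surface $\Sigma'$ with non-empty boundary, which contains $\Sigma$ in its interior. Given a metric $h$ on $\Sigma'$, we denote by $\lambda_1(h)$ its first Dirichlet eigenvalue.

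\textit{Step 1:} We find a metric $h_1 \geq h_0$ with $\lambda_1(h_1)>\sigma$. Let $s: \Sigma' \to [0,\infty)$ be a smooth function without critical points, and let $\nu = \frac{\nabla s}{|\nabla s|}$. We define $h_1$ by stretching the direction orthogonal to $\nu$ by the factor $e^{\Lambda s}$. Then $\nu$ has unit length with respect to $h_1$, and
\[\text{\rm div}_{h_1} \nu = \text{\rm div}_{h_0} \nu+\Lambda \, |\nabla s| \geq 4\sqrt{\sigma}\]
if $\Lambda$ is sufficiently large. For each function $u$ which vanishes on $\partial\Sigma'$, the divergence theorem gives $4\sqrt{\sigma} \int u^2 \leq 2 \int |u| \, |du|$, where all quantities refer to $h_1$. Thus, $\lambda_1(h_1) \geq 4\sigma$.

\textit{Step 2:} We restore the distances. Near $\partial\Sigma$, we choose a product metric $dr^2+d\theta^2$ which is larger than $h_0$. We interpolate between $h_1$ and this metric in a thin neighborhood of $\partial\Sigma$. By Lemma \ref{eigenvalue}, we obtain a metric $h_2 \geq h_0$ which is a product near $\partial\Sigma$ and satisfies $\lambda_1(h_2)>\sigma$.

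We next choose a finite set in the interior of $\Sigma$ which is $\varepsilon$-dense in $(\Sigma,h_2)$. We join each pair of its points by a smooth curve in the interior of $\Sigma$ which minimizes the $h_0$-length up to an error of $\varepsilon$. We interpolate between $h_2$ and $h_0$ in a thin neighborhood of these curves. By Lemma \ref{eigenvalue}, this gives a metric $h$ such that $h_0 \leq h \leq h_2$, $h=h_0$ on the curves, $h=h_2$ near $\partial\Sigma$, and $\lambda_1(h)>\sigma$. The distance functions on $\Sigma$ satisfy
\[d_{h_0} \leq d_h \leq d_{h_0}+5\varepsilon.\]

\textit{Step 3:} We choose the warping function. The first eigenfunction $f_1$ of $(\Sigma',h)$ is positive on $\Sigma$, and $-\Delta f_1 \geq \sigma f_1$. On a thin product collar $\{0 \leq r \leq r_0\}$ of $\partial\Sigma$, we put $f_2 = Q \sin(\sqrt{\sigma} \, r)$. Here, $Q$ is so large that $f_2>2f_1$ at $r=r_0$.

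Let $\mu: (0,\infty)^2 \to (0,\infty)$ be smooth, concave, nondecreasing in each variable, and homogeneous of degree $1$, with $\mu(s_1,s_2) = \min\{s_1,s_2\}$ unless $\frac{1}{2}<\frac{s_1}{s_2}<2$. We define $f_0 = \mu(f_1,f_2)$ on the collar, and $f_0=f_1$ elsewhere. By concavity and Euler's identity, $-\Delta f_0 \geq \sigma f_0$. Moreover, $f_0=f_2$ on a smaller collar $\{r \leq 2r_1\}$, where $r_1<\varepsilon$.

Let $f=\delta f_0$. Outside the set $\{r<r_1\}$, the quantities $A$ and $K$ are bounded and independent of $\delta$, while $\kappa \to \infty$ uniformly as $\delta \to 0$. Hence, if $\delta$ is sufficiently small, the hypotheses of Lemma \ref{criterion} hold there with $c=\frac{\sigma}{2}$.

\textit{Step 4:} We close up the manifold. On $\{r \leq 2r_1\}$, we may write
\[h = \frac{df^2}{P-\sigma f^2}+d\theta^2,\]
where $P = \delta^2Q^2\sigma<1$. We replace the constant $P$ by a smooth nonincreasing function $P(f)$, which equals $1$ near $f=0$ and is unchanged for $r \geq r_1$. On the collar, we obtain
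\[K=0, \qquad \kappa = \sigma+\frac{1-P}{f^2} \geq \sigma, \qquad A = \text{\rm diag} \Big ( \sigma-\frac{P'}{2f},0 \Big ).\]
Thus, Lemma \ref{criterion} again applies with $c=\frac{\sigma}{2}$.

Near $f=0$, the metric $g = h+f^2 \, g_{S^{n-2}}$ is the product of $\partial\Sigma$ with a ball in a round $(n-1)$-sphere. Hence, $g$ extends to a smooth metric on $\partial(\Sigma \times B^{n-1})$, and $\iso(g) \geq 2\sigma$. The change in $P$ only shortens a product collar of width less than $\varepsilon$, and the fibers have diameter at most $\pi\delta \max f_0$. This proves the first statement.

If $\Sigma$ is a disk, then $\partial(\Sigma \times B^{n-1}) = S^n$. Finally, removing a small disk from a two-sphere changes it by an arbitrarily small amount in the Gromov-Hausdorff distance. This completes the proof of Theorem \ref{surfaces}.

\appendix

\section{Two perturbation lemmata}

The first lemma is an instance of the local flexibility principle of B\"ar and Hanke \cite{Bar-Hanke}. We include the short proof.

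\begin{lemma}
\label{interpolation}
Suppose that $\iso(g)>\sigma>0$. Let $\gamma: [0,L] \to (S,g)$ be an embedded geodesic, let $I \subset (0,L)$ be a compact interval, and let $U$ be a neighborhood of $\gamma(I)$. Let $\bar{g}$ be the metric which, in the Fermi coordinates of $g$ along $\gamma$, has the standard form of constant curvature $\sigma$. Then there is a metric $g'$ with $\iso(g')>\sigma$, arbitrarily close to $g$ in $C^0$, which equals $\bar{g}$ near $\gamma(I)$, and which equals $g$ on $\gamma$ and outside a compact subset of $U$. The analogous statement holds for normal coordinates at a point.
\end{lemma}

\textbf{Proof.}
Let $r$ be the radial coordinate. Both $g$ and $\bar{g}$ agree with the Euclidean metric to first order on $\{r=0\}$. Hence, $k=\bar{g}-g$ satisfies $|k| \leq Cr^2$ and $|\partial k| \leq Cr$.

Fix a cutoff function $\xi(t)$ which equals $1$ near $I$ and is supported in a slightly larger interval. Given $\delta>0$, we can find a cutoff function $\chi(r)$ which equals $1$ near $0$, vanishes for $r \geq \delta$, and satisfies $r \, |\chi'|+r^2 \, |\chi''| \leq \delta$. Indeed, it suffices to let $\chi$ depend slowly on $\log r$. We put $s=\xi\chi$ and $g' = g+sk$.

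On $\{r \leq \delta\}$, the $1$-jets of $g$, $\bar{g}$, and $g'$ differ by $O(\delta)$, and
\[\partial^2 g' = (1-s) \, \partial^2 g+s \, \partial^2 \bar{g}+O(\delta).\]
Consequently, the curvature tensors satisfy $R' = (1-s) \, R+s \, \bar{R}+O(\delta)$. Since $\iso$ is concave and $\iso(\bar{R})=4\sigma$, we obtain $\iso(g')>\sigma$ if $\delta$ is sufficiently small. In the case of a point, we omit $\xi$. \\

\begin{lemma}
\label{eigenvalue}
Let $h$ and $h_i$ be metrics on a compact surface with boundary, with $C^{-1} h \leq h_i \leq Ch$ for a fixed constant $C$. Suppose that $h_i=h$ outside a set $E_i$, and the area of $E_i$ tends to $0$. Then $\liminf_{i \to \infty} \lambda_1(h_i) \geq \lambda_1(h)$.
\end{lemma}

\textbf{Proof.}
Let $u_i$ be the first eigenfunction of $h_i$, normalized in $L^2(h_i)$. We pass to a subsequence which realizes the lower limit, and along which $u_i \to u$ weakly in $H_0^1$ and strongly in $L^2$. Then $u$ has norm $1$ in $L^2(h)$. Since the area of $E_i$ tends to $0$, the forms $(1-1_{E_i}) \, du_i$ converge weakly to $du$ in $L^2$. Therefore,
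\[\lambda_1(h) \leq \int |du|_h^2 \leq \liminf_{i \to \infty} \int (1-1_{E_i}) \, |du_i|_h^2 \leq \liminf_{i \to \infty} \lambda_1(h_i).\]

\end{document}
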